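\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\E}{\mathbb E}
\newcommand{\p}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}[section]

\title{Sampling Biased Monotonic Surfaces at Every Bias}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Monotonic surfaces in $\Z^d$ can be sampled by a Markov chain that adds or removes one cube at a time, with one of the two moves favored by a factor $\lambda>1$. Greenberg, Randall and Streib showed that this chain is rapidly mixing when $d=2$ or $\lambda\geq d^2$, and conjectured that it is rapidly mixing for all $d$ and $\lambda$. We prove the conjecture for boxes. For every $d\geq2$ and every $\lambda>1$, the mixing time on a hypercube of volume $n$ is $\Theta(n)$, and the chain exhibits cutoff. The order of the mixing time is the same for fluctuating biases bounded away from one. In $\Z^3$ we prove rapid mixing for every uniform bias in every region, and obtain the linear bound conjectured by Caputo, Martinelli and Toninelli. For general regions in high dimension the conjecture is false: we show that the bias needed to guarantee rapid mixing is $(1+o(1))d/\ln d$. The upper bounds combine an exponential weight on the cubes with censoring along a randomly shifted grid.
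\end{abstract}

\section{Introduction}

This paper studies how long it takes to sample a random monotonic surface by local moves. A monotonic surface in $\Z^d$ is the boundary of a \emph{downset}, a stack of unit cubes in which each cube is supported in all $d$ coordinate directions. In two dimensions these surfaces are staircase walks, and in three they are plane partitions or, equivalently, lozenge tilings. The simplest way to sample them is to add or remove one cube at a time. The unbiased version of this chain is rapidly mixing in two and three dimensions \cite{LRS,Wilson}, and its mixing time on the hexagon was recently determined up to subpolynomial factors by Aggarwal and Toninelli \cite{AT}.

In the \emph{biased} chain, adding a cube is $\lambda>1$ times as likely as removing it, so that a downset $\sigma$ has stationary weight $\lambda^{|\sigma|}$. This chain models reversible self-assembly \cite{MSR}, and in two dimensions it is the asymmetric exclusion process. There Benjamini, Berger, Hoffman and Mossel \cite{BBHM} found the order of the mixing time, and Labb\'e and Lacoin \cite{LL} proved \emph{cutoff}, meaning that the distance to stationarity drops from near one to near zero in a negligible fraction of the mixing time.

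Less is known in higher dimensions. Greenberg, Randall and Streib \cite{GRS} used path coupling with an exponential metric to prove rapid mixing on a family of \emph{nice} regions when $d=2$ or $\lambda\geq d^2$. On a hypercube of volume $n$ their bound is $O(n)$. They also gave a hitting time argument for hypercubes with $\lambda\geq d$ (see Section~\ref{sec:censor}), and they conjectured that the chain mixes rapidly for every $\lambda>1$ in every dimension. For $d=3$ and any $\lambda>1$, Caputo, Martinelli and Toninelli \cite{CMT} treated boxes of side at most $M$, allowing a floor and a ceiling that are constant in one coordinate direction. They bounded the mixing time of the continuous-time chain by $O(M\ln^6M)$ and conjectured that it is $O(M)$. We know of no earlier polynomial bound for small bias when $d\geq4$, and of no earlier proof of cutoff when $d\geq3$.

\subsection{Our results}

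The conjecture of \cite{GRS} does not specify a family of regions, and it turns out that the answer depends on this choice.

For boxes the conjecture is true. For all $d\geq2$ and $\lambda>1$, the mixing time on a hypercube of volume $n$ is $\Theta(n)$, and we find its order for boxes of every shape (Theorem~\ref{thm:box}). The same result holds for \emph{fluctuating bias}, where each cube has its own bias, provided that the biases are at least a constant $\lambda>1$. They need not be bounded above. Some lower bound is necessary, since \cite{GRS} gives a slowly mixing square with all biases greater than one. For uniform bias we also prove cutoff in every dimension (Theorem~\ref{thm:cutoff}).

In three dimensions the conjecture is true for all regions, with arbitrary floor and ceiling (Theorem~\ref{thm:fast}). Our bound gives the $O(M)$ mixing time conjectured in \cite{CMT}. For $d\geq4$ the same theorem lowers the condition $\lambda\geq d^2$ to $\lambda\geq2d$, and for large $d$ it lowers it to $\lambda\geq d/(\ln d-4\ln\ln d)$.

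The last condition is asymptotically optimal. In every large dimension there is a uniform bias $\lambda>d/\ln d$ for which the chain needs $e^{\Omega(\sqrt n)}$ steps on a family of nice regions of volume $n$ (Theorem~\ref{thm:slow}). To summarize, let $\lambda_*(d)$ be the least number such that every fixed uniform bias $\lambda>\lambda_*(d)\geq1$ gives polynomial mixing on all nice regions of $\Z^d$. Then
\[
\lambda_*(3)=1\qquad\text{and}\qquad\lambda_*(d)=(1+o(1))\frac{d}{\ln d}\quad\text{as }d\to\infty .
\]

Our proofs use the exponential weights of \cite{GRS}. Applying such weights to block moves, and comparing the surface with partitions in a corner, are ideas from \cite{CMT}. The slow examples show, however, that block moves cannot contract all pairs of configurations in high dimension. For boxes we show instead that they contract the distance to one extreme configuration, which requires no decay of correlations.

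The paper is organized as follows. Section~\ref{sec:chain} defines the chain. Section~\ref{sec:censor} compares it with a censored chain that equilibrates blocks of constant size. Section~\ref{sec:box} proves the results for boxes, and Section~\ref{sec:general} treats general regions. Section~\ref{sec:concl} lists what remains open.

\section{The Markov chain}\label{sec:chain}

We identify $x\in\Z^d$ with the cube $x+[0,1]^d$, write $e_1,\dots,e_d$ for the unit vectors, and let $\one=(1,\dots,1)$ and $\N=\{0,1,\dots\}$. Throughout, $d\geq2$. For cubes in a finite set $R\subset\Z^d$, write $x\preceq y$ if some path in $R$ leads from $x$ to $y$ with steps in $\{e_1,\dots,e_d\}$.

\begin{definition}
The set $R$ is a \emph{region} if, whenever $x\preceq y$, it contains every $z\in\Z^d$ with $x\leq z\leq y$ coordinatewise. A \emph{downset} is a subset of $R$ closed downward under $\preceq$, and $\Omega$ is the set of downsets.
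\end{definition}

Boxes are regions, as is the set of cubes between any monotonic floor and ceiling. A union of cubes is \emph{nice} in the sense of \cite{GRS} if it is simply connected and meets each line parallel to $\one$ in a connected set. The cubes of a nice set form a region. Indeed, for $i\neq j$ some such line passes in turn through the interiors of $x$, $x+e_j$ and $x+e_i+e_j$, so consecutive steps of a path in $R$ can always be exchanged.

\begin{definition}
The \emph{level} of $x$ is $\lev(x)=x_1+\dots+x_d$. A \emph{diagonal} of $R$ is a maximal sequence $x\preceq x+\one\preceq x+2\cdot\one\preceq\cdots$. The region has \emph{volume} $n=|R|$, \emph{span} $\alpha$ equal to the number of diagonals, and \emph{height} $H=1+\max_R\lev-\min_R\lev$.
\end{definition}

A hypercube of side $h$ has $\alpha=h^d-(h-1)^d$ and $H=d(h-1)+1$, so $\alpha H=\Theta(n)$.

It is easier to keep track of a few cubes present than of a few cubes missing. We therefore replace $R$ by $-R$ and $\sigma$ by $-(R\setminus\sigma)$, so that \emph{from now on the bias favors removing cubes}. Each cube $x$ has a bias $\lambda_x\geq\lambda>1$, and the bias is \emph{uniform} if $\lambda_x=\lambda$ for all $x$. We write $q=1/\lambda$. Unless stated otherwise, constants depend only on $d$ and $\lambda$.

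\medskip
\noindent{\bf The biased Markov chain $\cM$.} From the current downset $\sigma$:
\begin{itemize}
\item Choose a diagonal, a sign $b\in\{\pm1\}$ and a number $p\in(0,1)$, uniformly and independently.
\item If $b=-1$, remove the highest cube of $\sigma$ on the diagonal, provided that the result is a downset.
\item If $b=+1$, let $x$ be the lowest cube of the diagonal outside $\sigma$. Add $x$ if $p\leq1/\lambda_x$ and the result is a downset.
\item In all other cases, stay at $\sigma$.
\end{itemize}

This is the chain of \cite{GRS}, except that they count diagonals through lattice points rather than cubes, which changes $\alpha$ by a bounded factor. Its transition matrix $P$ is irreducible, aperiodic and reversible with respect to
\[
\pi_R(\sigma)=\frac1{Z(R)}\prod_{x\in\sigma}\lambda_x^{-1}.
\]
We write $\pi=\pi_R$, and $\E_R$ for expectation under $\pi_R$. The mixing time $\tau(\eps)$ is the least $t$ such that $d_{tv}(P^t(\sigma,\cdot),\pi)\leq\eps$ for all $\sigma$. The continuous-time chain has generator $\cL=2\alpha(P-I)$. It makes each legal removal at rate $1$ and each legal addition of $x$ at rate $1/\lambda_x$, and one unit of its time corresponds to a Poisson number of steps with mean $2\alpha$.

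Let $X_t^\sigma$ be the chain started at $\sigma$, with the same random choices used for all $\sigma$. This coupling preserves inclusion. Hence $P$ maps increasing functions to increasing functions, and the distance to stationarity at time $t$ is at most $\p[X_t^R\neq X_t^\emptyset]$.

We use two facts about $\pi$ repeatedly. First, if $D$ is a downset and $U$ is an upward closed set disjoint from $D$, then $S=R\setminus(D\cup U)$ is a region. Conditioned on containing $D$ and avoiding $U$, a sample from $\pi_R$ is the union of $D$ and a sample from $\pi_S$. Second, $\pi_S$ is a log-modular measure on a distributive lattice, so by the FKG inequality \cite{FKG} any two increasing functions have nonnegative covariance.

\section{Censoring with exponential weights}\label{sec:censor}

A natural plan is to show that the volume of $X_t$ decreases in expectation at every step. This fails for every fixed bias once $d\geq4$. In a large four-dimensional box with a corner at the origin, consider the downset
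\[
\{x_1+x_2<k\}\cup\{x_3+x_4<k\}.
\]
It has $(k+1)^2$ cubes that can be added and only $2k$ that can be removed. In particular, the inequality between peaks and valleys that the arXiv version of \cite{GRS} uses for $\lambda\geq d$ does not hold in these dimensions. Theorem~\ref{thm:box} recovers the conclusion drawn from it.

We will measure progress over longer periods, and with weights. Translate $R$ so that its lowest level is $0$, fix $\mu>1$, and let
\[
w(x)=\mu^{\lev(x)},\qquad W(\sigma)=\sum_{x\in\sigma}w(x),\qquad A=(1-1/\mu)^{-d}.
\]
Then $w\geq1$, $W(R)\leq n\mu^H$, and
\begin{equation}\label{eq:cone}
\sum_{x\preceq y}w(x)\leq A\,w(y)\qquad\text{for all }y\in R.
\end{equation}

Fix a large integer $\ell$. For $s\in\{0,\dots,\ell-1\}$, define the \emph{grid}
\[
F_s=\{x\in R: x_i\equiv s \pmod \ell\text{ for some }i\}.
\]
If $s$ is uniform, each cube lies in $F_s$ with probability at most $d/\ell$. The grid cuts $R\setminus F_s$ into \emph{blocks}, one for each cell, and cubes in different blocks are never adjacent. Let $\cL_s$ be obtained from $\cL$ by suppressing all moves at cubes of $F_s$. Under $\cL_s$ the blocks evolve independently, each seeing only the grid cubes adjacent to it. The process converges to $\pi$ conditioned on $\sigma\cap F_s$, and we write $\Pi_s$ for the corresponding conditional expectation. Define
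\[
Q_s=e^{T\cL_s},\qquad Q=\frac1\ell\sum_{s=0}^{\ell-1}Q_s .
\]
These kernels are reversible with respect to $\pi$. They preserve increasing functions, because the coupling of Section~\ref{sec:chain} remains monotone when moves in $F_s$ are suppressed.

We now choose $T$. A block $B$ has at most $\ell^d$ cubes, removals have rate $1$, and additions have rate at most $1$. From any state, $B$ therefore reaches its lowest state compatible with the grid within one unit of time, with probability bounded below in terms of $\ell$ and $d$. So it converges to equilibrium at a uniform exponential rate. Put $W_B(\sigma)=W(\sigma\cap B)$. If $y$ is in or adjacent to $B$, then $W_B\leq\ell^d\mu^{d\ell}w(y)$. Hence there is $T=T(\ell,d,\mu)\geq1$ such that
\begin{equation}\label{eq:block}
|Q_sW_B(\sigma)-\Pi_sW_B(\sigma)|\leq w(y)/\ell
\end{equation}
for all $s$, all blocks $B$, all such $y$ and all $\sigma$.

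The next theorem transfers bounds from $Q$ to $\cM$. It is a form of the censoring inequality of Peres and Winkler \cite{PW}, and the proof is in the spirit of Fill and Kahn \cite{FK}. Let $\nu_\sigma$ be $\pi$ conditioned on containing $\sigma$.

\begin{theorem}\label{thm:censor}
For every $\sigma\in\Omega$ and all integers $k\geq0$ and $t\geq4\alpha Tk$,
\[
\p[X_t^\sigma\neq X_t^\emptyset]\leq2\left(\nu_\sigma Q^kW-Q^kW(\emptyset)\right).
\]
\end{theorem}

\begin{proof}
Inner products are in $L^2(\pi)$. For increasing $f$ and $g$, all terms of
\[
-\langle f,\cL g\rangle=\sum_{\rho\in\Omega}\ \sum_{x\text{ maximal in }\rho}\pi(\rho)\bigl(f(\rho)-f(\rho\setminus x)\bigr)\bigl(g(\rho)-g(\rho\setminus x)\bigr)
\]
are nonnegative, and $-\langle f,\cL_sg\rangle$ is the sum of those with $x\notin F_s$. Thus $\langle f,\cL g\rangle\leq\langle f,\cL_sg\rangle\leq0$. It follows that $\langle e^{u\cL}f,e^{(T-u)\cL_s}g\rangle$ has nonpositive derivative in $u\in[0,T]$. Averaging over $s$ gives $\langle f,e^{T\cL}g\rangle\leq\langle f,Qg\rangle$. Replacing one factor at a time, we obtain
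\[
\langle f,e^{kT\cL}g\rangle\leq\langle f,Q^kg\rangle .
\]

Now take the increasing function $f=(\nu_\sigma-\delta_\emptyset)/\pi$, and let $a_t=\langle f,P^tW\rangle$. Since $w\geq1$ and $X_t^\emptyset\subseteq X_t^\sigma$,
\[
\p[X_t^\sigma\neq X_t^\emptyset]\leq P^tW(\sigma)-P^tW(\emptyset)\leq a_t .
\]
Moreover $a_{t+1}-a_t=\langle f,\cL P^tW\rangle/(2\alpha)\leq0$. If $N$ is Poisson with mean $2\alpha Tk$, then $\p[N\leq t]\geq1/2$ by Markov's inequality, so
\[
a_t/2\leq\E[a_N]=\langle f,e^{kT\cL}W\rangle\leq\langle f,Q^kW\rangle.\qedhere
\]
\end{proof}

We also need to know that in equilibrium the surface stays close to the floor. The bound on the number of partitions used below is well known \cite{BPA}, and we include a short proof.

\begin{lemma}\label{lem:corner}
Suppose $1<\mu<\lambda$. There is $K=K(d,\lambda,\mu)$ such that in every region $S$,
\[
\E_S[W]\leq K\sum_{z\text{ minimal in }S}w(z),
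\]
and $\pi_S(z\notin\sigma)\geq1/K$ for every minimal cube $z$.
\end{lemma}

\begin{proof}
A downset of $\N^d$ with $m$ cubes is determined by its maximal cubes, each of which satisfies $\prod_j(x_j+1)\leq m$. The maximal cubes whose largest coordinate is $x_i$ project injectively along $e_i$ to points with $\prod_{j\neq i}(x_j+1)\leq m^{1-1/d}$. So there are $O(m^{1-1/d}\ln^{d-2}m)$ maximal cubes, each with at most $m^d$ possible positions, and there are $e^{o(m)}$ such downsets. Each has $W\leq m\mu^m$. Therefore
\[
K=\sum_{\sigma}(1+W(\sigma))\lambda^{-|\sigma|}<\infty,
\]
where the sum is over the finite downsets of $\N^d$.

For a minimal cube $z$, let $U_z=\{x\in S:x\succeq z\}$. This is a translate of a downset of $\N^d$, so $\E_{U_z}[W]\leq Kw(z)$ and $\pi_{U_z}(\emptyset)\geq1/K$. Conditioning $\pi_S$ on the increasing event $\sigma\supseteq S\setminus U_z$ gives $\sigma\cap U_z$ the law $\pi_{U_z}$. By FKG, $\E_S[W(\sigma\cap U_z)]\leq Kw(z)$ and $\pi_S(z\notin\sigma)\geq1/K$. Finally, the sets $U_z$ cover $S$.
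\end{proof}

\section{Fast mixing for every bias}\label{sec:box}

Call a region \emph{pointed} if it has a unique minimal cube. After a translation, a pointed region is a finite downset of $\N^d$. Every box is pointed.

\begin{theorem}\label{thm:box}
Let $d\geq2$ and $\lambda>1$. Let $R\subset\Z^d$ be a pointed region with span $\alpha$ and height $H$, and suppose that $\lambda_x\geq\lambda$ for all $x$. Then
\[
\tau(\eps)=O\bigl(\alpha(H+\ln\eps^{-1})\bigr).
\]
For each fixed $\eps\in(0,1)$ and all sufficiently large $H$, we also have $\tau(\eps)\geq\alpha H/d$. In particular, $\tau(\eps)=\Theta(n)$ on a hypercube of volume $n$.
\end{theorem}

\begin{theorem}\label{thm:cutoff}
Suppose in addition that the bias is uniform and $H\geq2$. For every $\eps\in(0,1/2)$ there is $C=C(d,\lambda,\eps)$ such that
\[
\tau(\eps)-\tau(1-\eps)\leq C\alpha\sqrt{H\ln H}.
\]
Hence $\cM$ has cutoff along every sequence of pointed regions with $H\to\infty$.
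\end{theorem}

The arXiv version of \cite{GRS} states its bounds with the length of the longest diagonal in place of $H$. The two are comparable for hypercubes, but the lower bound above shows that $H$ is the right parameter in general. For example, a $1\times h$ rectangle needs order $h^2$ steps.

Throughout this section, $R$ is a downset of $\N^d$ and $\mu=\sqrt\lambda$.

\subsection{Drift toward the empty downset}

Let $\rho$ be a downset. A minimal cube of $R\setminus\rho$ is either the origin or of the form $y+e_i$ with $y\in\rho$. Thus
\begin{equation}\label{eq:valleys}
\sum_{z\text{ minimal in }R\setminus\rho}w(z)\leq1+d\mu W(\rho).
\end{equation}
This is the step that uses the shape of the floor. By Lemma~\ref{lem:corner},
\begin{equation}\label{eq:nu}
\nu_\rho W=W(\rho)+\E_{R\setminus\rho}[W]\leq K+(1+d\mu K)W(\rho).
\end{equation}
So equilibrating above $\rho$ multiplies its weight by at most a constant, up to an additive error. A random grid, on the other hand, supports only an $O(1/\ell)$ fraction of the weight. Let $K'=K+1$.

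\begin{lemma}\label{lem:drift}
If $\ell$ is a large enough constant, then $QW(\sigma)\leq\frac12W(\sigma)+K'$ for all $\sigma\in\Omega$.
\end{lemma}

\begin{proof}
Fix $s$, and let $\rho$ be the smallest downset containing $\sigma\cap F_s$. By \eqref{eq:cone}, $W(\rho)\leq A\,W(\sigma\cap F_s)$. Conditioning $\pi$ to agree with $\sigma$ on $F_s$ is the same as conditioning $\nu_\rho$ on the decreasing event that no cube of $F_s\setminus\sigma$ is present. By FKG and \eqref{eq:nu},
\[
\Pi_sW(\sigma)\leq\nu_\rho W\leq K+(1+d\mu K)A\,W(\sigma\cap F_s).
\]

If a block $B$ contains neither a cube of $\sigma$ nor a minimal cube of $R\setminus\sigma$, then it never moves under $\cL_s$, and $Q_sW_B(\sigma)=\Pi_sW_B(\sigma)=0$. In each other block, apply \eqref{eq:block} with $y$ one of these cubes. Using \eqref{eq:valleys}, we get
\[
Q_sW(\sigma)\leq\Pi_sW(\sigma)+\frac{1+(1+d\mu)W(\sigma)}{\ell}.
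\]
The average of $W(\sigma\cap F_s)$ over $s$ is at most $dW(\sigma)/\ell$. Hence
\[
QW(\sigma)\leq K'+\frac{dA(1+d\mu K)+1+d\mu}{\ell}\,W(\sigma),
\]
and the numerator does not depend on $\ell$.
\end{proof}

Fix $\ell\geq16dK'$ for which Lemma~\ref{lem:drift} holds. To turn drift into coalescence we use Harris's argument, in the form given by Hairer and Mattingly \cite{HM}.

\begin{lemma}\label{lem:coalesce}
There are constants $C,c>0$ such that for all $\sigma\in\Omega$ and $t\geq0$,
\[
\p[X_t^\sigma\neq X_t^\emptyset]\leq C(1+W(\sigma))e^{-ct/\alpha}.
\]
\end{lemma}

\begin{proof}
Suppose $W(\rho)\leq8K'$. Then $|\rho|\leq8K'$, so the random grid misses $\rho$ with probability at least $1/2$. From any downset contained in $\rho$ there are at most $8K'(d+1)+1$ legal moves. When the grid misses $\rho$, there is therefore a probability bounded below that the only moves up to time $T$ are $|\rho|$ removals. So $Q(\rho,\emptyset)\geq\delta$ for a constant $\delta\in(0,1)$.

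Run two copies of $Q$ independently until they meet, and together afterwards. Let $\beta=\delta^2/(4K')$. For states $\rho\neq\rho'$, put $v=W(\rho)+W(\rho')$ and $D=1+\beta v$, and put $D=0$ when $\rho=\rho'$. Let $D'$ be the value of $D$ after one step from distinct states. If $v>8K'$, Lemma~\ref{lem:drift} gives
\[
\E[D']\leq1+\beta(v/2+2K')\leq1+\tfrac34\beta v\leq\frac{1+6\beta K'}{1+8\beta K'}\,D .
\]
If $v\leq8K'$, the copies meet with probability at least $\delta^2$, so
\[
\E[D']\leq1-\delta^2+\beta(v/2+2K')\leq(1-\delta^2/2)D .
\]
Thus $\E[D']\leq\gamma D$ for a constant $\gamma<1$. Start the copies from $\nu_\sigma$ and $\emptyset$. Since $|W(\rho)-W(\rho')|\leq D/\beta$,
\[
\nu_\sigma Q^kW-Q^kW(\emptyset)\leq\gamma^k\left(\beta^{-1}+\nu_\sigma W\right).
\]
Now apply \eqref{eq:nu} and Theorem~\ref{thm:censor} with $k=\lfloor t/(4\alpha T)\rfloor$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:box}]
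We have $n\leq H^d$, so $W(R)=e^{O(H)}$. The upper bound is Lemma~\ref{lem:coalesce} with $\sigma=R$.

For the lower bound, note that some coordinate axis contains at least $H/d$ cubes of $R$. At most one cube on this axis is removable at any time, so each step removes one with probability at most $1/(2\alpha)$. Start from $R$, and let $t\leq\alpha H/d$. The number of these removals is dominated by a binomial variable with mean at most $H/(2d)$. Hence $|X_t^R|\geq H/(4d)$ with probability tending to one as $H\to\infty$. But $\E_R|\sigma|\leq\E_R[W]\leq K$, so the distance to stationarity tends to one.
\end{proof}

\subsection{Cutoff}

Lemma~\ref{lem:coalesce} shows that the chain mixes soon after the stack becomes short along every axis. To prove cutoff, we show that these lengths are concentrated. Variance bounds of this kind are known for monotone growth models that commute with vertical shifts \cite{Cha}, and Lin and Smith \cite{LS} recently used a martingale over time intervals to prove cutoff for the North-East model. The point here is to use a different coupling for each axis.

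Let $f_i(\sigma)$ be the number of cubes of $\sigma$ on the $i$th coordinate axis.

\begin{lemma}\label{lem:var}
If the bias is uniform and $H\geq2$, then $\Var f_i(X_t^R)=O\bigl((t/\alpha)\ln H+\ln^2H\bigr)$.
\end{lemma}

\begin{proof}
Call a line parallel to $e_i$ a \emph{column}, and let $\sigma(u)$ be the number of cubes of $\sigma$ in column $u$. The lowest cubes of the columns that meet $R$ lie on distinct diagonals, so there are at most $\alpha$ such columns. We can therefore generate $\cM$ as follows. Select each of these columns with probability $1/\alpha$, doing nothing with the remaining probability, and then use $b$ and $p$ to propose lowering or raising the selected column by one. Raising $u$ is legal if and only if $\sigma(u)<R(u)$ and $\sigma(u)<\sigma(u-e_j)$ for all $j\neq i$ with $u_j>0$. Lowering $u$ is legal if and only if $\sigma(u)>\sigma(u+e_j)$ for all $j\neq i$.

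Couple two copies by using the same column, $b$ and $p$. Suppose that $\sigma(\cdot)\leq\rho(\cdot)+r$ for an integer $r\geq0$. Only a move in a column with $\sigma(u)=\rho(u)+r$ could violate this inequality. In such a column, the conditions above show that if $\sigma$ can rise then so can $\rho$, and if $\rho$ can fall then so can $\sigma$. Since the bias is uniform, the inequality is preserved. Hence $\|\sigma-\rho\|=\max_u|\sigma(u)-\rho(u)|$ never increases, and
\begin{equation}\label{eq:lip}
|P^kf_i(\sigma)-P^kf_i(\rho)|\leq\|\sigma-\rho\|\qquad\text{for all }k\geq0.
\end{equation}

Let $m=\lceil\ln H\rceil$, and divide $[0,t]$ into $\lceil t/(\alpha m)\rceil$ intervals of at most $\alpha m$ steps. Consider the martingale $P^{t-k}f_i(X_k)$ at the endpoints of these intervals. Over an interval $[k,k']$, the conditional variance of its increment is at most
\[
\E\Bigl[\bigl(P^{t-k'}f_i(X_{k'})-P^{t-k'}f_i(X_k)\bigr)^2\Bigm|X_k\Bigr]\leq\E\bigl[\max_uN_u^2\bigr].
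\]
Here we used \eqref{eq:lip}, and $N_u$ is the number of times that column $u$ is selected during the interval. We have $\E[e^{N_u}]\leq e^{2m}$, and there are at most $H^d\leq e^{dm}$ columns. So $\p[\max_uN_u\geq(d+2)m+r]\leq e^{-r}$ for $r\geq0$, and each increment has variance $O(m^2)$. Summing over the intervals proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cutoff}]
Constants in this proof may depend on $\eps$. Let $t=\tau(1-\eps)$, which is $O(\alpha H)$ by Theorem~\ref{thm:box}, and let $X=X_t^R$. Since $\pi(|\sigma|\leq2K/\eps)\geq1-\eps/2$, the definition of $t$ gives $\p[|X|\leq2K/\eps]\geq\eps/2$. By Chebyshev's inequality and Lemma~\ref{lem:var},
\[
\E f_i(X)\leq\frac{2K}\eps+\sqrt{\frac{2\Var f_i(X)}{\eps}}=O(\sqrt{H\ln H}).
\]
By Markov's inequality, there is $r=O(\sqrt{H\ln H})$ such that $\sum_if_i(X)\leq r$ with probability at least $1-\eps/2$. On this event $X\subseteq\prod_i[0,f_i(X))$, so $W(X)\leq r^d\mu^r$. At time $t$, all the coupled copies lie between $\emptyset$ and $X$. By Lemma~\ref{lem:coalesce}, they coalesce within a further $O(\alpha r)$ steps with conditional probability at least $1-\eps/2$.
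\end{proof}

\section{General regions}\label{sec:general}

When the floor has many minimal cubes, the stationary distribution no longer concentrates on a few small downsets, and it can have a phase transition. We first give conditions that rule this out, and then construct an example.

\begin{theorem}\label{thm:fast}
Let $R\subset\Z^d$ be any region, with volume $n$, span $\alpha$ and height $H$. Then
\[
\tau(\eps)=O\bigl(\alpha(H+\ln n+\ln\eps^{-1})\bigr)
\]
in each of the following cases:
\begin{enumerate}
\item $d\leq3$ and the bias is uniform, with any value $\lambda>1$;
\item $d\geq4$ and $\lambda_x\geq2d$ for all $x$;
\item $d$ is sufficiently large and $\lambda_x\geq d/(\ln d-4\ln\ln d)$ for all $x$.
\end{enumerate}
\end{theorem}

A region inside a three-dimensional box of side $M$ has $H+\ln n=O(M)$. So case 1 gives mixing time $O(M)$ in continuous time, as conjectured in \cite{CMT}.

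\begin{theorem}\label{thm:slow}
For every sufficiently large $d$, there are a uniform bias $\lambda>d/\ln d$ and nice regions of $\Z^d$, with volume $n\to\infty$, on which $\tau(1/4)=e^{\Omega(\sqrt n)}$.
\end{theorem}

\subsection{Path coupling from bounded influence}

For a region $S$ and $y\in S$, define
\[
p_S(y)=\pi_S(y\in\sigma),\qquad I_S(y)=\E_S[W\mid y\in\sigma]-\E_S[W\mid y\notin\sigma].
\]
We call $I_S(y)$ the \emph{influence} of $y$. It is nonnegative by FKG. The next lemma reduces both quantities to the case of minimal cubes.

\begin{lemma}\label{lem:chainrule}
List the cubes $x\preceq y$ of $S$ by increasing level as $z_1,\dots,z_m=y$, and let $S^i=S\setminus\{z_1,\dots,z_{i-1}\}$. Then $z_i$ is minimal in $S^i$, and
\[
p_S(y)=\prod_{i=1}^mp_{S^i}(z_i),\qquad I_S(y)\leq\sum_{i=1}^mI_{S^i}(z_i).
\]
\end{lemma}

\begin{proof}
Condition on $z_1,\dots,z_m$ being present, one at a time. This gives the product formula. The $i$th conditioning raises the expectation of $W$ by $(1-p_{S^i}(z_i))I_{S^i}(z_i)$, and the total increase is $(1-p_S(y))I_S(y)$. The inequality follows because $p_S(y)\leq p_{S^i}(z_i)$ for each $i$.
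\end{proof}

We now follow the usual route from spatial mixing to rapid mixing for monotone systems \cite{MO,DSVW}, using path coupling \cite{BD} in the exponential metric of \cite{GRS}.

\begin{lemma}\label{lem:criterion}
Suppose there are constants $\mu>1$ and $\chi$ such that $I_S(z)\leq\chi w(z)$ for every region $S\subseteq R$ and every minimal cube $z$ of $S$. Then $\tau(\eps)=O(\alpha(H+\ln n+\ln\eps^{-1}))$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:chainrule} and \eqref{eq:cone}, $I_S(y)\leq A\chi w(y)$ for every $y\in S$. Let $\sigma$ and $\rho=\sigma\cup\{y\}$ be downsets with $y\notin\sigma$, and put $\Delta_s=Q_sW(\rho)-Q_sW(\sigma)$.

If $y\notin F_s$, then only the block containing $y$ contributes to $\Delta_s$. It has the same equilibrium in both copies, so $\Delta_s\leq2w(y)/\ell$ by \eqref{eq:block}.

If $y\in F_s$, let $S$ be the region that remains after conditioning $\pi$ to agree with $\sigma$ on $F_s\setminus\{y\}$. Then $\Pi_sW(\rho)-\Pi_sW(\sigma)=I_S(y)$. At most $2d$ blocks are adjacent to $y$, and the other blocks evolve identically in the two copies. By \eqref{eq:block}, $\Delta_s\leq(A\chi+4d/\ell)w(y)$.

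Averaging over $s$ and taking $\ell$ large gives
\[
QW(\rho)-QW(\sigma)\leq\frac{dA\chi+4d}{\ell}\,w(y)\leq\frac{w(y)}2.
\]
In other words, $\frac12W-QW$ is increasing. Since $Q$ preserves increasing functions, $2^{-k}W-Q^kW$ is increasing for every $k$, by induction. Hence $Q^kW(R)-Q^kW(\emptyset)\leq2^{-k}n\mu^H$. Apply Theorem~\ref{thm:censor} with $\sigma=R$.
\end{proof}

\subsection{Every bias in three dimensions}

Luby, Randall and Sinclair \cite{LRS} and Wilson \cite{Wilson} analyzed unbiased lozenge tilings through moves that change a whole tower of cubes. We show that resampling a column also contracts in the biased case, with suitable weights. The weights depend on the direction of the columns, and we combine the three directions at the end.

\begin{proof}[Proof of Theorem~\ref{thm:fast}, case 1]
We verify the hypothesis of Lemma~\ref{lem:criterion}. A region of $\Z^2$ is also a region of $\Z^3$, so assume $d=3$. Choose $r$ with $\sqrt\lambda<r<(1+\lambda)/2$, and set
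\[
\mu=(qr^2)^{1/3}\in(1,\lambda),\qquad\kappa=1-\frac{2qr}{1+q}>0.
\]
Let $z$ be minimal in a region $S$. Translating multiplies $I_S(z)$ and $w(z)$ by the same factor, so we may assume $z=0$. Define
\[
v_i(x)=q^{x_i}r^{\lev(x)-x_i},\qquad V_i(\sigma)=\sum_{x\in\sigma}v_i(x).
\]

In this proof, a column is a maximal run of cubes of $S$ in direction $e_3$. Given $\sigma$, call a cube $x\in S$ \emph{held} if $x+e_1$ or $x+e_2$ is in $\sigma$. Call it \emph{blocked} if $x-e_1$ or $x-e_2$ is in $S\setminus\sigma$, and \emph{free} if it is neither held nor blocked. Because $S$ is a region, the held cubes form an initial segment of each column and the blocked cubes form a disjoint final segment.

Suppose the free cubes of column $u$ are those with $a\leq x_3<b$, where $a\leq b$. Given the other columns, the stack in $u$ consists of the cubes with $x_3<j$, where $j\in\{a,\dots,b\}$ has probability proportional to $q^j$. Its contribution to $V_3$ is $c_u-r^{x_1+x_2}q^j/(1-q)$, where $c_u$ depends only on the column. The useful identity is
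\[
\E[q^j]=\frac{\sum_{j=a}^bq^{2j}}{\sum_{j=a}^bq^j}=\frac{q^a+q^{b+1}}{1+q}.
\]
It shows that the expected contribution of the column increases by $\frac q{1+q}v_3(x)$ when a blocked cube $x$ becomes free, and by $\frac1{1+q}v_3(x)$ when a free cube $x$ becomes held.

Now add a maximal cube $y$ to a downset $\sigma$. The only possible changes of status are that $y+e_1$ or $y+e_2$ becomes free, and that $y-e_1$ or $y-e_2$ becomes held. These four cubes lie in different columns. Since $r^2\geq\lambda$, each change increases the expected contribution of its column by at most
\[
\max\left\{\frac{qr}{1+q},\frac1{r(1+q)}\right\}v_3(y)=\frac{qr}{1+q}v_3(y).
\]
As in \cite{GRS}, at most two of the changes occur. Indeed, if $y+e_1$ and $y-e_2$ are both in $S$, then so is $y'=y+e_1-e_2$. The cube $y+e_1$ can become free only if $y'\in\sigma$, whereas $y-e_2$ was free only if $y'\notin\sigma$. The same argument applies to $y+e_2$ and $y-e_1$.

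Let $\Pi_u$ be conditional expectation under $\pi_S$ given all columns other than $u$, and let $G=\sum_u(\Pi_u-I)$. When $y$ is added, the term of $GV_3$ for the column of $y$ decreases by $v_3(y)$. The other terms together increase by at most $(1-\kappa)v_3(y)$. Hence $GV_3+\kappa V_3$ is a decreasing function. Let $g$ be the indicator of $z\in\sigma$, and let $u$ be the column of $z$. Every other column satisfies $\Cov(\Pi_{u'}V_3-V_3,g)=0$. By FKG,
\[
\kappa\Cov(V_3,g)\leq-\Cov(GV_3,g)=\E_S[g\,(V_3-\Pi_uV_3)]\leq\sum_{x\in u}v_3(x)\leq\frac1{1-q},
\]
where the last step uses that $z=0$ is the lowest cube of $u$. By symmetry, the same bound holds for $V_1$ and $V_2$.

Finally, $w=(v_1v_2v_3)^{1/3}\leq(v_1+v_2+v_3)/3$, and the indicator of each cube has nonnegative covariance with $g$. So $\Cov(W,g)\leq1/(\kappa(1-q))$. Adding $z$ to the downsets that omit it shows that $p_S(z)\geq q/(1+q)$, and Lemma~\ref{lem:corner} gives $1-p_S(z)\geq1/K$. Therefore
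\[
I_S(z)=\frac{\Cov(W,g)}{p_S(z)(1-p_S(z))}\leq\frac{K(1+q)}{\kappa q(1-q)}.\qedhere
\]
\end{proof}

\subsection{Fast mixing in higher dimensions}

Here we bound influences by a recursion in the style of Weitz \cite{Weitz}. A region with two levels is a bipartite hard-core model with unequal activities, and correlation decay for such models was studied by Cannon and Perkins \cite{CP}. To handle any number of levels we use the geometry of the lattice.

Let $z$ be minimal in $S$. Its \emph{children} are the cubes $z+e_j\in S$. A child is \emph{private} if it is minimal in $S\setminus\{z\}$, and $z$ is \emph{thin} if it has at most one private child. A minimal cube may have $d$ private children, but we will see that its children are always thin when the recursion reaches them.

\begin{lemma}\label{lem:recursion}
Suppose that $1/\lambda_x\leq q$ for all $x$, and that $0<\theta\leq\eta\leq1/2$ and $0<\chi'\leq\chi$ satisfy
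\begin{align}
q(1-\theta)^{-d}&\leq\frac\eta{1-\eta},&1+\mu d\theta\max\{\chi',2\eta\chi\}&\leq\chi,\label{eq:general}\\
q&\leq\theta(1-d\theta\eta),&1+\mu\theta(\chi'+2d\eta\chi)&\leq\chi'.\label{eq:thin}
\end{align}
Then every minimal cube $z$ of every region $S$ satisfies $p_S(z)\leq\eta$ and $I_S(z)\leq\chi w(z)$. If $z$ is thin, then $p_S(z)\leq\theta$ and $I_S(z)\leq\chi'w(z)$.
\end{lemma}

\begin{proof}
We use induction on $|S|$. Let $y_1,\dots,y_k$ be the children of $z$, where $0\leq k\leq d$. Put $S_1=S\setminus\{z\}$ and $S_{j+1}=S_j\setminus\{x:x\succeq y_j\}$. Conditioning on $z\in\sigma$ leaves the region $S_1$, and conditioning on $z\notin\sigma$ leaves $S_{k+1}$. Also, $\pi_{S_{j+1}}$ is $\pi_{S_j}$ conditioned on $y_j\notin\sigma$. Writing $p_j=p_{S_j}(y_j)$ and $I_j=I_{S_j}(y_j)$, we obtain by telescoping
\begin{equation}\label{eq:rec}
\frac{p_S(z)}{1-p_S(z)}=\frac{Z(S_1)}{\lambda_zZ(S_{k+1})}\leq q\prod_{j=1}^k\frac1{1-p_j},\qquad I_S(z)=w(z)+\sum_{j=1}^kp_jI_j.
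\end{equation}

Fix a child $y=y_j=z+e_a$, and let $S'$ be obtained from $S_j$ by deleting the cubes strictly below $y$. We claim that $y$ is thin in $S'$. Suppose that $y+e_b\in S'$ with $b\neq a$. Then $z+e_b\in S$, because $S$ is a region. This cube lies in none of the upward closed sets that were deleted, since $y+e_b$ does not, and it is not below $y$. So it belongs to $S'\setminus\{y\}$, and $y+e_b$ is not private. Only $y+e_a$ can be private, which proves the claim.

Let $m$ be the number of cubes $x\preceq y$ in $S_j$. The child $y$ is private in $S$ exactly when $m=1$. In that case the induction hypothesis gives
\[
p_j\leq\theta,\qquad p_jI_j\leq\mu\theta\chi'w(z).
\]
If $m\geq2$, Lemma~\ref{lem:chainrule}, the claim and the induction hypothesis give $p_j\leq\theta\eta^{m-1}$ and $I_j\leq m\chi\mu w(z)$. Since $m\eta^{m-1}\leq2\eta$, we get
\[
p_j\leq\theta\eta,\qquad p_jI_j\leq2\mu\theta\eta\chi w(z).
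\]
Substituting in \eqref{eq:rec} and using \eqref{eq:general} gives the bounds for general $z$. If $z$ is thin, the odds in \eqref{eq:rec} are at most $q/((1-\theta)(1-d\theta\eta))$, and the influence is at most $(1+\mu\theta\chi'+2d\mu\theta\eta\chi)w(z)$. The remaining bounds follow from \eqref{eq:thin}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fast}, cases 2 and 3]
By Lemma~\ref{lem:criterion}, it suffices to find parameters for Lemma~\ref{lem:recursion}. In case 2, take
\[
q=\frac1{2d},\quad\theta=\frac2{3d},\quad\eta=\frac1d,\quad\mu=\frac65,\quad\chi=\chi'=5.
\]
The first inequality in \eqref{eq:general} holds because $(1-\theta)^{-(d-1)}\leq e^{2/3}<2$ and $\theta\leq\eta$. The second holds with equality. For \eqref{eq:thin}, we have $\theta(1-d\theta\eta)\geq5/(9d)>q$ and $1+12/d\leq5$.

In case 3, let $\Lambda=\ln d$ and take
\[
q=\frac{\Lambda-4\ln\Lambda}d,\quad\theta=q\Bigl(1+\frac1\Lambda\Bigr),\quad\eta=\frac3{\Lambda^3},\quad\mu=\chi'=2,\quad\chi=5\Lambda.
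\]
For large $d$ we have $\theta\leq\eta$ and $d\theta\leq\Lambda-4\ln\Lambda+1\leq\Lambda$. Hence $q(1-\theta)^{-d}\leq(e+o(1))\Lambda^{-3}\leq\eta$. The other three inequalities follow from
\[
1+4\Lambda\leq5\Lambda,\qquad(1+\Lambda^{-1})(1-3\Lambda^{-2})\geq1,\qquad1+4\theta+60/\Lambda\leq2.\qedhere
\]
\end{proof}

\subsection{Slow mixing with uniform bias}

We build a region with two levels whose lower level is distributed as an Ising model at low temperature with no external field. The connection between downsets and ferromagnetic Ising models is known \cite{GJ}. The task here is to realize it inside $\Z^d$ with a single bias. To find the bottleneck we use a Peierls argument with fault lines, as in Randall \cite{Ran}.

\begin{proof}[Proof of Theorem~\ref{thm:slow}]
Let $m$ be the least odd integer with $m\geq80d/\ln d$, and let $k=d-m-4$, which is positive for large $d$. Let $L\geq60$ be even. From each side of the $L\times L$ square grid, delete alternate edges, namely those that match its $L-2$ non-corner vertices in pairs. In the resulting graph $\Gamma$, every vertex has degree $2$ or $4$. Let $G$ be the Cartesian product of the complete graph $K_m$ and $\Gamma$. Thus each vertex $u$ of $\Gamma$ becomes a clique $\{(a,u):1\leq a\leq m\}$, and neighboring cliques are joined by a perfect matching.

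\medskip
\noindent\emph{The region.} Write $\Z^d=\Z^m\times\Z^2\times\Z^2\times\Z^k$. The region $R$ has three kinds of cubes.
\begin{itemize}
\item For each vertex $(a,u)$ of $G$, the \emph{site} $(e_a,u,-u,0)$.
\item For each edge of $G$, the coordinatewise maximum of its two sites.
\item For each site $(e_a,u,-u,0)$, the cubes $(e_a,u,-u,e_c)$, where $1\leq c\leq k$ if $u$ has degree $2$ in $\Gamma$, and $1\leq c\leq k-1$ if $u$ has degree $4$.
\end{itemize}
The sites lie on one level and the other cubes on the next, so $R$ is a region, and $n=\Theta(L^2)$. A cube of the second kind lies above exactly its two sites. A cube of the third kind is a private child of its site.

We check that the union of the closed cubes is nice. Suppose that a point $\xi$ lies strictly between points of cubes $x,y\in R$, in this order, on a line directed along $\one$. Then $x\leq\lfloor\xi\rfloor\leq y$, and since $R$ has two consecutive levels, $\lfloor\xi\rfloor\in\{x,y\}$. So the line meets the union in a connected set. For simple connectivity, note that in the first $m$ and last $k$ coordinates every cube contains the value $1$, so we can contract these coordinates. The other four coordinates form two planes, one for each coordinate $u_i$ of $u$. In each plane the sites project to a chain of squares $(u_i,-u_i)+[0,1]^2$ meeting at corners. Any other square that occurs shares two adjacent sides with this chain and retracts onto them. So the union is homotopy equivalent to a product of two such chains, which is contractible.

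\medskip
\noindent\emph{The Ising model.} Let $t_x\in\{0,1\}$ indicate whether the site $x$ is in $\sigma$, and let $k_x$ be its number of private children. Summing over the upper level shows that $(t_x)$ has probability proportional to
\[
\prod_x\bigl(q(1+q)^{k_x}\bigr)^{t_x}\prod_{\{x,y\}\in E(G)}(1+q)^{t_xt_y}.
\]
We have $t_xt_y=(t_x+t_y-|t_x-t_y|)/2$. By construction, $k_x+\deg_G(x)/2$ takes the same value $N=d-(m+7)/2$ at every site. Choose $q$ to be the positive solution of
\[
q(1+q)^N=1.
\]
Then the probability of $(t_x)$ is proportional to $e^{-JD}$, where $J=\frac12\ln(1+q)$ and $D$ is the number of edges of $G$ whose endpoints disagree.

The function $q(1+q)^N$ is increasing in $q$. As $d\to\infty$, its value at $(\ln d)/(2d)$ tends to zero, and its value at $(\ln d)/d$ is $(e^{-40}+o(1))\ln d$. Hence, for large $d$,
\[
\frac{\ln d}{2d}<q<\frac{\ln d}d,\qquad Jm\geq0.4\,qm\geq16.
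\]
In particular $\lambda=1/q>d/\ln d$, and $\lambda$ does not depend on $L$.

\medskip
\noindent\emph{Fault lines are unlikely.} Give each grid vertex the sign $+$ or $-$ according to whether most of the sites in its clique are present or absent. Call the vertex \emph{mixed} if the minority in its clique has more than $m/8$ sites. A mixed clique has at least $m^2/16$ disagreeing internal edges, and any clique has at most $4m$ external edges. Comparing with a constant configuration of the clique, we see that, conditioned on all other sites, a given vertex is mixed with probability at most
\[
2^me^{-J(m^2/16-4m)}\leq2^me^{64-m}=:\delta .
\]
So any $j$ given vertices are all mixed with probability at most $\delta^j$, and $\delta\to0$ as $d\to\infty$.

A \emph{cut} is the set of edges of the full grid crossed by a self-avoiding dual path that enters through one side, leaves through the opposite side, and otherwise stays inside. A cut divides the vertices into two parts. It has $r\geq L$ edges, at most two of which are missing from $\Gamma$, and there are at most $2L3^r$ cuts with $r$ edges. Call a cut a \emph{fault} if at most four of its edges join vertices of equal sign. Let $\cF$ be the event that there is a fault.

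Fix a cut with $r$ edges. The probability that more than $r/40$ of their endpoints are mixed is at most $4^r\delta^{r/40}$. Suppose instead that at most $r/40$ are mixed and that the cut is a fault. Then all but at most $r/10+6\leq r/5$ of its edges belong to $\Gamma$ and join unmixed vertices of opposite signs. For each such edge, at least $3m/4$ of the $m$ corresponding edges of $G$ disagree. Flipping all sites on one side of the cut therefore reduces $D$ by at least
\[
\frac{4r}5\cdot\frac m2-\frac r5\cdot m=\frac{rm}5.
\]
The flip is injective, so this case has probability at most $e^{-Jmr/5}\leq e^{-16r/5}$. For large $d$, both bounds are at most $6^{-r}$, and
\[
\pi(\cF)\leq\sum_{r\geq L}2L3^r\cdot2\cdot6^{-r}=8L2^{-L}.
\]

\medskip
\noindent\emph{The bottleneck.} Let $\cA_+$ be the event that the full grid has both a left-right and a top-bottom path of $+$ vertices, and define $\cA_-$ similarly. Any left-right path meets any top-bottom path, so these events are disjoint. They have equal probability by symmetry.

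Suppose there is no fault, and fix a vertex $v$. Every cut then contains an edge that joins equal signs and is not incident to $v$. By planar duality, such edges contain crossings in both directions. Thus $\cA_+$ or $\cA_-$ occurs, and whichever occurs is witnessed by paths that avoid $v$. It follows that $1/4\leq\pi(\cA_+)\leq1/2$. Since a step of $\cM$ changes the sign of at most one vertex, it also follows that the chain can leave $\cA_+$ only from $\cF$.

For any set $\cA$ with $0<\pi(\cA)\leq1/2$, the conductance bound \cite[Theorem 7.4]{LP} states that
\[
\tau(1/4)\geq\frac{\pi(\cA)}{4\sum_{\sigma\in\cA}\pi(\sigma)P(\sigma,\cA^c)}.
\]
Taking $\cA=\cA_+$ gives $\tau(1/4)\geq1/(16\pi(\cF))\geq2^L/(128L)=e^{\Omega(\sqrt n)}$.
\end{proof}

\section{Conclusions}\label{sec:concl}

We have shown that a biased surface growing in a box reaches equilibrium in the optimal time, with cutoff, for every uniform bias and in every dimension. In a general region the same upper bound, with an additional $\ln n$ term, holds for every uniform bias in three dimensions. In high dimensions the floor can create a phase transition, and the bias needed to exclude it is asymptotic to $d/\ln d$.

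Several questions remain. Our slow examples need a very large dimension, and we do not know whether $\lambda_*(4)>1$. Theorem~\ref{thm:fast} gives only $\lambda_*(4)\leq8$. The proof of cutoff does not locate the mixing time, and we have not shown that $\tau(\eps)/n$ converges for hypercubes when $d\geq3$. Finally, our constants deteriorate as $\lambda\to1$, so the results do not cover the unbiased chain, or biases that tend to one quickly with the size of the region.

\begin{thebibliography}{99}
\small

\bibitem{AT} A.~Aggarwal and F.~Toninelli. Mixing times for Glauber dynamics of lozenge tilings of the hexagon. arXiv:2605.26664, 2026.

\bibitem{BBHM} I.~Benjamini, N.~Berger, C.~Hoffman and E.~Mossel. Mixing times of the biased card shuffling and the asymmetric exclusion process. \emph{Trans. Amer. Math. Soc.} 357, 2005.

\bibitem{BPA} D.~P.~Bhatia, M.~A.~Prasad and D.~Arora. Asymptotic results for the number of multidimensional partitions of an integer and directed compact lattice animals. \emph{J. Phys. A} 30, 1997.

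\bibitem{BD} R.~Bubley and M.~Dyer. Path coupling: a technique for proving rapid mixing in Markov chains. \emph{Proc. FOCS}, 1997.

\bibitem{CP} S.~Cannon and W.~Perkins. Counting independent sets in unbalanced bipartite graphs. \emph{Proc. SODA}, 2020. arXiv:1906.01666.

\bibitem{CMT} P.~Caputo, F.~Martinelli and F.~L.~Toninelli. Convergence to equilibrium of biased plane partitions. \emph{Random Structures Algorithms} 39, 2011. arXiv:0903.5079.

\bibitem{Cha} S.~Chatterjee. Superconcentration in surface growth. arXiv:2103.09199, 2021.

\bibitem{DSVW} M.~Dyer, A.~Sinclair, E.~Vigoda and D.~Weitz. Mixing in time and space for lattice spin systems: a combinatorial view. \emph{Random Structures Algorithms} 24, 2004.

\bibitem{FK} J.~A.~Fill and J.~Kahn. Comparison inequalities and fastest-mixing Markov chains. \emph{Ann. Appl. Probab.} 23, 2013.

\bibitem{FKG} C.~M.~Fortuin, P.~W.~Kasteleyn and J.~Ginibre. Correlation inequalities on some partially ordered sets. \emph{Comm. Math. Phys.} 22, 1971.

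\bibitem{GJ} L.~A.~Goldberg and M.~Jerrum. The complexity of ferromagnetic Ising with local fields. \emph{Combin. Probab. Comput.} 16, 2007.

\bibitem{GRS} S.~Greenberg, D.~Randall and A.~P.~Streib. Sampling biased monotonic surfaces using exponential metrics. arXiv:1704.07322, 2017. Journal version in \emph{Combin. Probab. Comput.} 29, 2020.

\bibitem{HM} M.~Hairer and J.~C.~Mattingly. Yet another look at Harris' ergodic theorem for Markov chains. In \emph{Seminar on Stochastic Analysis, Random Fields and Applications VI}, Birkh\"auser, 2011.

\bibitem{LL} C.~Labb\'e and H.~Lacoin. Cutoff phenomenon for the asymmetric simple exclusion process and the biased card shuffling. \emph{Ann. Probab.} 47, 2019.

\bibitem{LP} D.~A.~Levin and Y.~Peres. \emph{Markov Chains and Mixing Times}, second edition. American Mathematical Society, 2017.

\bibitem{LS} N.~Lin and A.~Smith. Cutoff and a limit shape for the North-East model in the open ergodic regime. arXiv:2612.15842, 2026.

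\bibitem{LRS} M.~Luby, D.~Randall and A.~Sinclair. Markov chain algorithms for planar lattice structures. \emph{SIAM J. Comput.} 31, 2001.

\bibitem{MSR} U.~Majumder, S.~Sahu and J.~H.~Reif. Stochastic analysis of reversible self-assembly. \emph{J. Comput. Theor. Nanosci.} 5, 2008.

\bibitem{MO} F.~Martinelli and E.~Olivieri. Approach to equilibrium of Glauber dynamics in the one phase region. I. The attractive case. \emph{Comm. Math. Phys.} 161, 1994.

\bibitem{PW} Y.~Peres and P.~Winkler. Can extra updates delay mixing? \emph{Comm. Math. Phys.} 323, 2013.

\bibitem{Ran} D.~Randall. Slow mixing of Glauber dynamics via topological obstructions. \emph{Proc. SODA}, 2006.

\bibitem{Weitz} D.~Weitz. Counting independent sets up to the tree threshold. \emph{Proc. STOC}, 2006.

\bibitem{Wilson} D.~B.~Wilson. Mixing times of lozenge tiling and card shuffling Markov chains. \emph{Ann. Appl. Probab.} 14, 2004.

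\end{thebibliography}
\end{document}
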